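\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Sharp $L^p$-estimates for the wave equation\\ associated to the Gru\v{s}in operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=-\Delta_x-|x|^2\Delta_u$ be the Gru\v{s}in operator on $\R^n\times\R^m$, and put $d=n+m$. We determine all $p\in[1,\infty]$ and $\alpha\ge0$ for which $\exp(it\sqrt G)(1+G)^{-\alpha/2}$ is bounded on $L_p(\R^d)$. There is no restriction on the dimensions or on the support of the data. For $n\ge2$ the range is the Euclidean one, including the endpoint $\alpha=(d-1)|1/p-1/2|$ when $1<p<\infty$. For $n=1$ the critical index is the same, but the endpoint estimate fails for every $p\ne2$. For $1<p<\infty$ the exact additional loss is then the factor $(\log(2+G))^{|1/p-1/2|}$.
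\end{abstract}

\section{Introduction}

\subsection{Context and background}

Let $n,m\ge1$ and $d:=n+m$. The \emph{Gru\v{s}in operator}
\[
G:=-\Delta_x-|x|^2\Delta_u,\qquad (x,u)\in\R^n\times\R^m,
\]
is positive and essentially selfadjoint on $C_0^\infty(\R^d)$. It fails to be elliptic on $x=0$. The Cauchy problem
\[
\partial_t^2v+Gv=0,\qquad v|_{t=0}=f,\qquad \partial_tv|_{t=0}=g
\]
is solved by $v=\cos(t\sqrt G)f+G^{-1/2}\sin(t\sqrt G)g$. For fixed $t\ne0$ we ask for which $p$ and $\alpha$ the \emph{wave estimates}
\begin{equation}\label{wave}
\Big\|\frac{\cos(t\sqrt G)}{(1+G)^{\alpha/2}}f\Big\|_p\le C\|f\|_p,\qquad
\Big\|\frac{\sin(t\sqrt G)}{\sqrt G\,(1+G)^{(\alpha-1)/2}}g\Big\|_p\le C\|g\|_p
\end{equation}
hold. The \emph{critical index} is $\alpha(d,p):=(d-1)|1/p-1/2|$.

\subsubsection*{Wave estimates for elliptic operators}

Miyachi \cite{Mi} and Peral \cite{Pe} proved the analogue of \eqref{wave} for the Laplacian on $\R^d$, for $1<p<\infty$ and $\alpha\ge\alpha(d,p)$. Seeger, Sogge and Stein \cite{SSS} extended this to Fourier integral operators, and hence to elliptic operators on compact manifolds.

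\subsubsection*{Wave estimates for sub-Laplacians}

On Heisenberg groups, M\"uller and Stein \cite{MSt} obtained the range $\alpha>\alpha(d,p)$, with $d$ the topological dimension. M\"uller and Seeger \cite{MSe} reached the endpoint for $1<p<\infty$ on all groups of Heisenberg type. Martini and M\"uller \cite{MM2} proved the range $\alpha>\alpha(d,p)$ on M\'etivier groups. By a theorem of Martini, M\"uller and Nicolussi Golo \cite{MMN}, no sub-Laplacian admits a smaller critical index.

\subsubsection*{Wave estimates for the Gru\v{s}in operator}

Meyer \cite{Me} proved \eqref{wave} for $n=m=1$ and $\alpha>|1/p-1/2|$, for data supported in a fixed strip $|x|\le C$. He conjectured the corresponding statement for $m=1$ and all $n$, and he outlined a conditional argument for removing the strip. For $m=1$ and $n\ge2$, Jotsaroop and Thangavelu \cite{JT} showed that $G^{-1/2}\sin\sqrt G$ is bounded on $L_p$ if $|1/p-1/2|<1/(n+2)$. They expected that $n+2$ can be replaced by $n$. The sharp multiplier theorems of Martini and Sikora \cite{MSi} and of Martini and M\"uller \cite{MM1} give \eqref{wave} for $\alpha>d\,|1/p-1/2|$. To our knowledge this is the best range known for general data.

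\subsection{The main results}

\begin{Theorem}\label{T1}
Let $1\le p\le\infty$, $\alpha\ge0$ and $t\ne0$. The operator $\exp(it\sqrt G)(1+G)^{-\alpha/2}$ is bounded on $L_p(\R^d)$ if and only if one of the following holds:
\begin{itemize}
\item[(a)] $\alpha>\alpha(d,p)$;
\item[(b)] $\alpha=\alpha(d,p)$, $1<p<\infty$ and $n\ge2$;
\item[(c)] $p=2$.
\end{itemize}
The same condition is necessary and sufficient for both estimates in \eqref{wave} to hold.
\end{Theorem}

This contains Meyer's theorem and his conjecture on higher dimensions, without the strip. It also gives the range expected in \cite{JT}, together with its endpoint when $1<p<\infty$. For $n=1$, and in particular in the plane, the endpoint estimate is false. The next theorem measures by how much.

\begin{Theorem}\label{T2}
Let $n=1$, $1<p<\infty$ and $\beta\in\R$, and let $w(s)$ be one of $e^{is}$, $\cos s$, $\sin s$. The operator
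\[
w(\sqrt G)\,(1+G)^{-\alpha(d,p)/2}\,(\log(2+G))^{-\beta}
\]
is bounded on $L_p(\R^d)$ if and only if $\beta\ge|1/p-1/2|$.
\end{Theorem}

The same dichotomy appears on $L_1$ at a single frequency.

\begin{Theorem}\label{T3}
Let $0\ne\psi\in C_0^\infty((1/2,2))$. For large $\lambda$,
\[
\big\|\psi(\sqrt G/\lambda)\exp(i\sqrt G)\big\|_{1\to1}\sim
\begin{cases}\lambda^{(d-1)/2},&n\ge2,\\ \lambda^{(d-1)/2}\log\lambda,&n=1.\end{cases}
\]
\end{Theorem}

\subsubsection*{A short sketch of the proof}

Put $U:=(-\Delta_u)^{1/2}$. As in \cite{MSt,Me}, we decompose the joint spectrum into pieces where $\sqrt G\sim\lambda$ and $U\sim\lambda T$. Geometrically, $T$ counts the oscillations of a geodesic about $x=0$ in unit time. Following \cite{MSe}, we express each piece through the Schr\"odinger group. We then sum first in $\lambda$, by a Hardy space estimate, and afterwards in $T$.

For small $T$ we obtain classical Fourier integral operators, uniformly in the position. For $T\gtrsim1$ there are caustics. Complex phases are a known way to pass them \cite{LSV,MM2}. Here we expand the data in Gaussians, which the harmonic oscillator transports exactly. Integration by parts in the time variable and a weighted $L_2$-estimate in $u$ then give the bound $\lambda^{(d-1)/2}T^{-(n-1)/2}$ on $L_1$.

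This is summable over dyadic $T$ only if $n\ge2$. If $n=1$, we construct data in a single small box whose components have different values of $T$. They are orthogonal at time $0$ and are essentially disjointly supported at time $1$. This produces the logarithm.

\subsection{Organization of this paper}

Section 2 collects the tools. In Section 3 we reduce all upper bounds to two propositions, which are proved in Sections 4 and 5. Section 6 contains the lower bounds.

Throughout, $L$ is an arbitrarily large integer on which implicit constants may depend, and $\jb{x}:=(1+|x|^2)^{1/2}$.

\section{Preliminaries}

\subsection{The functional calculus for $G$ and $U$}

We write $z=(x,u)$ and $\widehat f(x,\mu):=\int e^{-i\mu\cdot u}f(x,u)\,du$, and we put $\rho:=|\mu|$. Other Fourier transforms are denoted by $\cF$. The partial Fourier transform turns $U$ into multiplication by $\rho$, and it turns $G$ into
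\[
H_\mu:=-\Delta_x+\rho^2|x|^2,
\]
which has spectrum $\rho(n+2\mathbb N_0)$. In particular $U\le G$.

Conjugation by the dilation $(x,u)\mapsto(rx,r^2u)$ changes $F(G,U)$ into $F(r^2G,r^2U)$ and preserves operator norms on $L_p$. Since $G$ is real and selfadjoint, $F(G)$ and $\overline F(G)$ have the same norm on $L_p$ and on $L_{p'}$.

We use the following known facts. Let $B(z,r)$ be the ball of the control metric of $G$.
\begin{itemize}
\item[(G1)] $|B(z,r)|\sim r^d\max\{r,|x|\}^m$, the heat kernel of $G$ satisfies Gaussian upper bounds for this metric, and $\cos(t\sqrt G)$ propagates supports with speed at most $1$. See \cite{RS} and \cite[Proposition 3]{MSi}.
\item[(G2)] If $\supp F\subseteq[1/2,2]$, then $\sup_{t>0}\|F(t\sqrt G)\|_{1\to1}\lesssim\|F\|_{C^d}$. See \cite[Proposition 3]{MM1}.
\item[(G3)] If $|s^lF^{(l)}(s)|\le1$ for $l\le d$, then $\|F(\sqrt G)\|_{p\to p}\le C_p$ for $1<p<\infty$. See \cite[Theorem 1]{MM1}.
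\end{itemize}
Decomposing $F(s)-F(0)e^{-s^2}$ dyadically, we obtain from (G1) and (G2)
\begin{equation}\label{weak}
\sup_{t>0}\|F(t\sqrt G)\|_{p\to p}\lesssim\sup_{s\ge0}\sum_{l\le d}(1+s)^{l+1}|F^{(l)}(s)|,\qquad1\le p\le\infty.
\end{equation}

\subsection{The Schr\"odinger group}

Put $S_\mu(\tau):=\exp(i\tau H_\mu/(2\rho))$. This group has period $4\pi$. For $|\tau|<\pi/2$, Mehler's formula reads
\begin{equation}\label{mehler}
S_\mu(\tau)\phi(x)=\frac{(\cos\tau)^{-n/2}}{(2\pi)^n}\int\exp\Big(i\frac{x\cdot\xi}{\cos\tau}+i\frac{\tan\tau}{2\rho}\big(|\xi|^2+\rho^2|x|^2\big)\Big)\cF\phi(\xi)\,d\xi .
\end{equation}
For $y,\xi\in\R^n$ define
\begin{gather*}
\Gamma_{y,\xi}(x):=\exp\big(i\rho\,\xi\cdot(x-y)-\rho|x-y|^2/2\big),\\
y_\tau:=y\cos\tau-\xi\sin\tau,\qquad\xi_\tau:=\xi\cos\tau+y\sin\tau.
\end{gather*}
Then, for all $\tau\in\R$,
\begin{equation}\label{gauss}
S_\mu(\tau)\Gamma_{y,\xi}=e^{in\tau/2}\,e^{i\rho(\xi_\tau\cdot y_\tau-\xi\cdot y)/2}\,\Gamma_{y_\tau,\xi_\tau}.
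\end{equation}
Both formulas are classical (see \cite{Fo}) and can be checked by differentiating in $\tau$.

The following subordination formula is due to M\"uller and Seeger \cite[Section 4]{MSe}.

\begin{lemma}\label{sub}
Let $\lambda\ge1$, and let $\psi$ range over a bounded subset of $C_0^\infty([1/2,2])$. Then
\[
\psi(\sqrt G/\lambda)e^{i\sqrt G}=\lambda^{1/2}\int e^{i\lambda/(4s)}q(s)\,e^{isG/\lambda}\,ds+E,
\]
where $q$ stays in a bounded subset of $C_0^\infty([1/8,2])$ and $\|E\|_{p\to p}\lesssim\lambda^{-L}$ for $1\le p\le\infty$.
\end{lemma}

\begin{proof}
With $F(v):=\psi(\sqrt v)e^{i\lambda\sqrt v}$, the left-hand side equals
\[
\frac{\lambda}{2\pi}\int\cF F(\lambda s)\,e^{isG/\lambda}\,ds,\qquad\text{where}\quad
\cF F(\lambda s)=\int2r\psi(r)e^{i\lambda(r-sr^2)}\,dr.
\]
Insert a cut-off supported in $[1/8,2]$ and equal to $1$ on $[1/5,3/2]$. Since $r-sr^2=\frac1{4s}-s(r-\frac1{2s})^2$, stationary phase gives the main term. For $s\notin[1/5,3/2]$ we have $|1-2sr|\gtrsim1+|s|$. So the rest is $F_1(G/\lambda^2)$, where all Schwartz seminorms of $F_1$ are $O(\lambda^{-L})$. Now apply \eqref{weak}.
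\end{proof}

\section{Reductions}

\subsection{Reduction to $t=1$ and $p\le2$}

By scaling and complex conjugation we may take $t=1$. Indeed, the functions $((1+t^{-2}s^2)/(1+s^2))^{\pm\alpha/2}$ differ from constants by functions to which \eqref{weak} applies. The same is true of $(1+s^{-2})^{\pm1/2}$ for $s\ge1$, and low frequencies are harmless by \eqref{weak}. Hence the pair of estimates \eqref{wave} is equivalent to the boundedness of $e^{i\sqrt G}(1+G)^{-\alpha/2}$.

The case $p=2$ follows from the spectral theorem. By duality we assume from now on that $1\le p<2$.

\subsection{Dyadic decomposition}

Fix $\chi\in C_0^\infty((1/2,2))$, real-valued, with $\sum_{k\in\Z}\chi(2^{-k}s)=1$ for $s>0$. Put $\eta(s):=1-\sum_{k\ge1}\chi(2^{-k}s)$. Let $(\psi_k)_{k\ge1}$ be a bounded family in $C_0^\infty([1/2,2])$. We may assume that only finitely many $\psi_k$ are nonzero, because our bounds do not depend on their number.

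Let $c=2^{j_0}$ be a small constant, to be chosen in Section 4. Define
\[
W_k:=\psi_k(2^{-k}\sqrt G)e^{i\sqrt G},\qquad W_k^{\el}:=W_k\,\eta(2^{-k-j_0}U),\qquad W_{k,j}:=W_k\,\chi(2^{-k-j}U).
\]
Since $U\le G$, we have $W_{k,j}=0$ for $j>k+2$. Thus
\begin{equation}\label{dec}
W_k=W_k^{\el}+\sum_{j_0<j\le k+2}W_{k,j}.
\end{equation}

\begin{prop}\label{PA}
We have $\|W_k^{\el}\|_{1\to1}\lesssim2^{k(d-1)/2}$ and, for $1<p<2$,
\[
\Big\|\sum_k2^{-k\alpha(d,p)}W_k^{\el}\Big\|_{p\to p}\lesssim1.
\]
\end{prop}

\begin{prop}\label{PB}
For $j>j_0$ we have $\|W_{k,j}\|_{1\to1}\lesssim2^{k(d-1)/2}\,2^{-j(n-1)/2}$ and, for $1<p<2$,
\[
\Big\|\sum_k2^{-k\alpha(d,p)}W_{k,j}\Big\|_{p\to p}\lesssim2^{-j(n-1)(1/p-1/2)}.
\]
\end{prop}

\subsection{The upper bounds in Theorems \ref{T1} and \ref{T3}}

Summing the $L_1$-bounds over $j$ in \eqref{dec} gives the upper bounds in Theorem \ref{T3}. Interpolation with $L_2$ yields $\|W_k\|_{p\to p}\lesssim k\,2^{k\alpha(d,p)}$. For a suitable bounded family $(\psi_k)$ we have
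\[
(1-\eta)(\sqrt G)\,e^{i\sqrt G}(1+G)^{-\alpha/2}=\sum_{k\ge1}2^{-k\alpha}W_k .
\]
This proves boundedness in case (a) of Theorem \ref{T1}. In case (b) we sum the $L_p$-bounds of the two propositions over $j$. The series converges because $n\ge2$.

\subsection{The upper bound in Theorem \ref{T2}}

Let $n=1$, $1<p<2$, $\alpha=\alpha(d,p)$ and $\beta\ge1/p-1/2$. It suffices to treat $w(s)=e^{is}$. For a suitable bounded family $(\psi_k)$, the high frequency part of our operator is $\sum_{l\ge0}A_l$, where
\[
A_l:=2^{-l(1/p-1/2)}\sum_{2^l\le k<2^{l+1}}2^{-k\alpha}W_k .
\]
We use a standard consequence of Khintchine's inequality, duality and H\"older's inequality. Suppose that $P_j$ are selfadjoint operators such that the sums $\sum\pm P_j$ are uniformly bounded on $L_p$ and $L_{p'}$. Then
\begin{equation}\label{LP}
\Big\|\sum_jP_jg_j\Big\|_p^p\lesssim\sum_j\|g_j\|_p^p,\qquad\sum_{j\in I}\|P_jf\|_p^p\lesssim(\#I)^{1-p/2}\|f\|_p^p .
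\end{equation}

\emph{Step 1. The $A_l$ are uniformly bounded on $L_p$.} Take a real $\tilde\chi\in C_0^\infty((0,\infty))$ equal to $1$ on $[1/8,8]$. Put
\[
\Pi_{k,k'}:=\chi(2^{-k}\sqrt G)\,\tilde\chi(2^{-k'}U),\qquad P_j:=\sum_{k\in\Z}\Pi_{k,k+j}.
\]
For signs $\epsilon_k,\epsilon'_{k'}$, the operator $\sum\epsilon_k\epsilon'_{k'}\Pi_{k,k'}$ is bounded on $L_p$ and $L_{p'}$, by (G3) and the Euclidean Mikhlin theorem. So the square function $(\sum|\Pi_{k,k'}f|^2)^{1/2}$ is bounded on both spaces, and the same holds with wider cut-offs. By duality, $\sum\epsilon_{k,k'}\Pi_{k,k'}$ is bounded for arbitrary signs. Hence \eqref{LP} applies to the $P_j$.

We have $W_{k,j}=P_jW_{k,j}P_j$, and only $O(2^l)$ values of $j$ occur in $A_l$. By Proposition \ref{PB} and \eqref{LP},
\[
\Big\|\sum_j\sum_{2^l\le k<2^{l+1}}2^{-k\alpha}W_{k,j}f\Big\|_p^p\lesssim\sum_{j_0<j\le2^{l+1}+1}\|P_jf\|_p^p\lesssim2^{l(1-p/2)}\|f\|_p^p .
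\]
Together with Proposition \ref{PA} this gives $\|A_l\|_{p\to p}\lesssim1$.

\emph{Step 2. Localization.} Apply (G3) and \eqref{LP} to spectral cut-offs of $\sqrt G$ adapted to the blocks $A_l$. This gives $\|\sum_lA_lf\|_p^p\lesssim\sum_l\|A_lf\|_p^p$.

Put $\kappa_l:=2^{2^l}$, and write $A_l=F_l(\sqrt G)$ with $F_l$ even. Then $|F_l|\lesssim\kappa_l^{-\alpha}$ and $\supp F_l\subseteq[-\kappa_l^2,\kappa_l^2]$. For $|t|\ge3/2$, the function $\cF F_l(t)$ and its derivatives are $O((\kappa_l|t|)^{-L})$. Cutting off $\cF F_l$ smoothly, we obtain an even function $F_l^0$ with $\supp\cF F_l^0\subseteq[-2,2]$, such that the Schwartz seminorms of $F_l-F_l^0$ are $O(\kappa_l^{-L})$. By \eqref{weak} we may replace $A_l$ by $A_l^0:=F_l^0(\sqrt G)$.

By (G1), $A_l^0$ enlarges supports by at most $2$, and $\R^d$ is covered by unit balls whose triples have bounded overlap. It therefore remains to show that
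\begin{equation}\label{loc}
\sum_l\|A_l^0f\|_p^p\lesssim|B|
\end{equation}
whenever $f$ is supported in a unit ball $B$ and $\|f\|_p^p=|B|$.

\emph{Step 3. Splitting according to size.} We have $|F_l^0(s)|\lesssim\kappa_l^{-\alpha}(1+\kappa_l^{-4}s^2)^{-L}$. The heat kernel bounds give $\|(1+r^2G)^{-L}\delta_z\|_2\lesssim|B(z,r)|^{-1/2}$, which we use with $r=\kappa_l^{-2}$. With H\"older's inequality on the triple of $B$, we get for $g$ supported in $B$
\[
\|A_l^0g\|_p\lesssim|B|^{1/p-1/2}\min\big\{\kappa_l^{-\alpha}\|g\|_2,\ \kappa_l^{2d}|B|^{-1/2}\|g\|_1\big\}.
\]
Put $K:=(2d+1)/(p-1)$. Split $f=f_l'+f_l+f_l''$, where $f'_l$ is the part of $f$ with $|f|\le\kappa_l^{\alpha/2}$ and $f_l''$ is the part with $|f|>\kappa_l^K$. Then $\|f_l'\|_2\le\kappa_l^{\alpha/2}|B|^{1/2}$ and $\|f_l''\|_1\le\kappa_l^{-2d-1}|B|$. By this and Step 1,
\[
\|A_l^0f\|_p\lesssim(\kappa_l^{-\alpha/2}+\kappa_l^{-1})|B|^{1/p}+\|f_l\|_p .
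\]
If $f_l(z)\ne0$, then $\frac\alpha2 2^l<\log_2|f(z)|\le K2^l$. For given $z$ this holds for $O(1)$ values of $l$. So $\sum_l\|f_l\|_p^p\lesssim|B|$, and \eqref{loc} follows.\qed

\section{The proof of Proposition \ref{PA}}

We use the theorem of Seeger, Sogge and Stein in the following form; see \cite{SSS} and \cite[Chapter IX, \S\S3--4]{St}. Let $b(z,\zeta)$ be compactly supported in $z\in\R^d$ and vanish near $\zeta=0$. On a conic neighbourhood of $\supp b$, let $\Phi(z,\zeta)$ be real, smooth and homogeneous of degree $1$ in $\zeta$, with $\det\partial_z\partial_\zeta\Phi\ne0$. Consider the operator
\[
f\mapsto\int e^{i\Phi(z,\zeta)}\,b(z,\zeta)\,\cF f(\zeta)\,d\zeta.
\]
It is bounded on $L_p$, $1<p<\infty$, if $b\in S^{-\alpha(d,p)}_{1,0}$. Its norm on $L_1$ is $O(\lambda^{(d-1)/2})$ if $b\in S^0_{1,0}$ is supported where $|\zeta|\sim\lambda$. The bounds are uniform for $b$ in a bounded set of symbols and $\Phi$ in a smooth family with compact parameter set.

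\subsection{Calculations for the phase function}

Let $\lambda=2^k$, $\zeta=(\xi,\mu)$ and $Q:=|\xi|^2+|x|^2|\mu|^2$. We apply Lemma \ref{sub} and \eqref{mehler}. Up to an error of norm $O(\lambda^{-L})$ on every $L_p$,
\[
W_k^{\el}f(z)=(2\pi)^{-d}\int e^{iz\cdot\zeta}\sigma_k(x,\zeta/\lambda)\,\cF f(\zeta)\,d\zeta,
\]
where
\begin{align*}
\sigma_k(x,\zeta)&:=\lambda^{1/2}\,\eta(|\mu|/c)\int e^{i\lambda h(s,x,\zeta)}q_k(s)(\cos2s|\mu|)^{-n/2}\,ds,\\
h(s,x,\zeta)&:=\frac1{4s}+\Big(\frac1{\cos2s|\mu|}-1\Big)x\cdot\xi+\frac{\tan2s|\mu|}{2|\mu|}\,Q .
\end{align*}
Since $2|\mu||x\cdot\xi|\le Q$, we have for small $s|\mu|$
\begin{equation}\label{hs}
\partial_sh=-\frac1{4s^2}+Q\,\big(1+O(s|\mu|)\big),\qquad\partial_s^2h=\frac1{2s^3}+O(|\mu|Q).
\end{equation}
Consider the cone $|\mu|<100c\,Q^{1/2}$ and the range $10^{-2}\le sQ^{1/2}\le10^2$. If $c$ is small, then $\partial_s^2h\sim Q^{3/2}$ there, and $h$ has a unique critical point in $s$, close to $\frac12Q^{-1/2}$. Let $h_*(x,\zeta)$ be the critical value. It is homogeneous of degree $1$ in $\zeta$, because $h(s/r,x,r\zeta)=r\,h(s,x,\zeta)$.

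The function $h$ is a smooth function of $s$, $\xi$, $|\mu|$ and $|\mu|x$. These quantities are bounded on the cone when $Q=1$. Hence $\partial_x\partial_\xi h_*=O(c)$. We now fix $c$ so small that $\det(I+\partial_x\partial_\xi h_*)\ge1/2$. The mixed Hessian of $\Phi:=z\cdot\zeta+h_*(x,\zeta)$ is block triangular and has this same determinant.

\subsection{Uniformity in $x$}

Fix $x_0\in\Z^n$, put $R:=\jb{x_0}$, and let $x$ range over a bounded neighbourhood of the cube $x_0+[0,1]^n$. Replace $(u,\mu)$ by $(Ru,\mu/R)$. This changes neither operator norms nor the determinant above.

In the new variables $Q+|\mu|^2/R^2\sim|\zeta|^2$. Moreover, $h$ is a smooth function of $s$, $x-x_0$, $\zeta$ and of the parameter $(1/R,x_0/R)$, which lies in a compact set. To see this, note that $(\sec v-1)/v^2$ and $(\tan v)/v$ are smooth functions of $v^2$, so that $x$ enters only through $x/R$.

Let $\vartheta\in C_0^\infty([1/64,64])$ be equal to $1$ on $[1/32,32]$. For $Q\notin[1/32,32]$ and $s\in[1/8,2]$, formula \eqref{hs} gives $|\partial_sh|\gtrsim1+Q\sim\jb{\zeta}^2$. The higher $s$-derivatives of $h$ are $O(1+Q)$. Hence $(1-\vartheta(Q))\sigma_k$ and its $\zeta$-derivatives are $O(\lambda^{-L}\jb{\zeta}^{-L})$. This part of the operator has a kernel of size $O(\lambda^{-L}\jb{z-z'}^{-L})$.

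On the support of $\vartheta(Q)\sigma_k$ we are inside the cone, and $|\zeta|\sim1$. Stationary phase with parameters gives
\[
\vartheta(Q)\sigma_k=e^{i\lambda h_*}b_k(x,\zeta),
\]
where the derivatives of $b_k$ are bounded uniformly in $k$ and $x_0$. In particular, $\sum_k2^{-k\alpha}b_k(x,2^{-k}\zeta)$ is a symbol of order $-\alpha$, uniformly in $x_0$.

Let $A$ be the main term of either $2^{-k(d-1)/2}W_k^{\el}$, with $p=1$, or $\sum_k2^{-k\alpha(d,p)}W_k^{\el}$, with $1<p<2$. Let $D$ be a unit cube lying over $x_0+[0,1]^n$, with centre $z_D$. The theorem quoted above gives $\|Af\|_{L_p(D)}\lesssim\|f\|_p$. Since $\nabla_\zeta h_*$ is bounded, integration by parts in $\zeta$ shows that the kernel of the $k$-th term is $O(2^{-kL}|z-z'|^{-L})$ for large $|z-z'|$. Therefore
\[
\|Af\|_{L_p(D)}\lesssim\|\jb{z-z_D}^{-d-1}f\|_p .
\]
Summing over the translates of $D$ in the $u$-direction, we obtain
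\[
\int_{x\in x_0+[0,1]^n}|Af|^p\,dz\lesssim\int\jb{x-x_0}^{-n-1}|f|^p\,dz .
\]
This inequality is invariant under dilations in $u$, so it also holds in the original variables. Summation over $x_0$ completes the proof.\qed

\section{The proof of Proposition \ref{PB}}

\subsection{Scaling}

Put $\lambda:=2^k$, $T:=2^j$ and $\Lambda:=\lambda/T$. Then $T\gtrsim1$, and we may assume $\Lambda\ge1/4$. Let $\widetilde W_{k,j}$ arise from $W_{k,j}$ on replacing $(G,U)$ by $(T^2G,T^2U)$. This conjugation does not depend on $k$, so it suffices to estimate the operators $\widetilde W_{k,j}$.

Apply Lemma \ref{sub} and substitute $\tau=2sT\rho/\Lambda$. We find that $\widetilde W_{k,j}$ differs by an operator of norm $O(\lambda^{-L})$ on $L_1$ from the operator $V$ given by
\begin{equation}\label{V}
\widehat{Vf}(\cdot,\mu):=(\Lambda/T)^{1/2}\int b(\tau/T,\rho/\Lambda)\,e^{iT^2\rho/(2\tau)}\,S_\mu(\tau)\widehat f(\cdot,\mu)\,d\tau .
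\end{equation}
Here $b(s,r):=(2r)^{-1}q_k(s/(2r))\chi(r)$ stays in a bounded subset of $C_0^\infty([1/8,8]\times[1/2,2])$.

\subsection{Two lemmata}

\begin{lemma}\label{beam}
Let $y,\xi\in\R^n$ and $\cE:=(1+|y|^2+|\xi|^2)^{1/2}$. Then
\[
\int b(\tau/T,\rho/\Lambda)\,e^{iT^2\rho/(2\tau)}S_\mu(\tau)\Gamma_{y,\xi}(x)\,d\tau=\int_{T/8}^{8T}e^{i\rho\,\Theta(\tau,x)}\,\tilde b(\tau,x,\rho)\,d\tau .
\]
Here $\Theta$ is real and independent of $\rho$, the function $\tilde b$ vanishes unless $\Lambda/2\le\rho\le2\Lambda$, and
\begin{gather*}
|\Theta|\lesssim T\cE^2(1+|x-y_\tau|),\qquad|(\Lambda\partial_\rho)^l\tilde b|\lesssim_l\omega(\tau)\,e^{-\Lambda|x-y_\tau|^2/8},
\end{gather*}
with a weight $\omega$ satisfying $\int_{T/8}^{8T}\omega\,d\tau\lesssim T\Lambda^{-1/2}\cE^{-L}$.
\end{lemma}

\begin{proof}
By \eqref{gauss} the integrand is $b\,e^{in\tau/2}e^{i\rho\Theta-\rho|x-y_\tau|^2/2}$, with
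\[
\Theta:=\frac{T^2}{2\tau}+\xi_\tau\cdot(x-y_\tau)+\frac{\xi_\tau\cdot y_\tau-\xi\cdot y}2 .
\]
The bound for $\Theta$ is clear. Define $\varphi$ and $\Xi$ by
\[
\varphi(\tau):=\frac{T^2}{2\tau}+\frac{|y|^2+|\xi|^2}{2}\,\tau,\qquad i\Theta-\frac{|x-y_\tau|^2}2=i\varphi+\Xi.
\]
Since $\partial_\tau y_\tau=-\xi_\tau$ and $\partial_\tau\xi_\tau=y_\tau$, we find
\[
\partial_\tau\Xi=(iy_\tau-\xi_\tau)\cdot(x-y_\tau),\qquad|\partial_\tau^l\Xi|\lesssim\cE|x-y_\tau|+\cE^2\quad(l\ge2).
\]
Put $D:=\rho^{-1/2}\cE^{-1}\partial_\tau$ and $\sigma:=\rho D\varphi=\rho^{1/2}\varphi'/\cE$. As $\rho,T\gtrsim1$, we have for $l\ge1$
\[
|D^l\sigma|+|D^l(b\,e^{in\tau/2})|\lesssim1,\qquad|\rho D^l\Xi|\lesssim1+\rho^{1/2}|x-y_\tau| .
\]
We integrate by parts $L+2$ times, using the identity $e^{i\rho\varphi}=(1+i\sigma)^{-1}(1+D)e^{i\rho\varphi}$. The new amplitude $\tilde b$ is $e^{-\rho|x-y_\tau|^2/2}$ times a finite sum of products. Each product consists of a power $(1+i\sigma)^{-l}$ with $l\ge L+2$ and of factors of the three types just estimated. The quantities $\sigma$, $D^l\sigma$ and $\rho D^l\Xi$ are homogeneous in $\rho$, so $\rho\partial_\rho$ preserves their bounds. Powers of $\rho^{1/2}|x-y_\tau|$ are absorbed by the Gaussian. This gives the estimate for $\tilde b$ with
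\[
\omega:=(1+\Lambda^{1/2}|\varphi'|/\cE)^{-L-2}.
\]
If $\cE\ge20$, then $\varphi'\gtrsim\cE^2$ on $[T/8,8T]$, and so $\omega\lesssim\Lambda^{-1/2}\cE^{-L}$. If $\cE\le20$, we use $\varphi''\sim1/T$ to get $\int\omega\,d\tau\lesssim T\Lambda^{-1/2}$.
\end{proof}

\begin{lemma}\label{shell}
Let $\Theta\in\R$ and $r>0$, and let $F\in C_0^\infty(\R^m)$ be supported in $|\mu|\ge1/(2r)$. Then
\[
\|\cF^{-1}(e^{i\Theta|\mu|}F)\|_{L_1(\R^m)}\lesssim r^{1/2}(r+|\Theta|)^{(m-1)/2}\sum_{|\gamma|\le2m}r^{-|\gamma|}\|\partial^\gamma F\|_2 .
\]
\end{lemma}

\begin{proof}
Put $\varpi(u):=(|u|^2-\Theta^2)/(r(r+|\Theta|))$. Multiplying $\cF^{-1}(e^{i\Theta|\mu|}F)$ by $\varpi$ amounts to replacing $F$ by
\[
-\frac1{r(r+|\Theta|)}\Big(\Delta_\mu+2i\Theta\,\partial_\rho+\frac{i(m-1)\Theta}\rho\Big)F .
\]
This is an operator of order two in $r^{-1}\partial_\mu$. On $\rho\ge1/(2r)$, its coefficients and all their $r^{-1}\partial_\mu$-derivatives are bounded. By Plancherel's theorem, the $L_2$-norm of $(1+|\varpi|)^m\cF^{-1}(e^{i\Theta|\mu|}F)$ is therefore controlled by the sum over $\gamma$.

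Moreover $1+|\varpi(u)|\gtrsim1+\big||u|-|\Theta|\big|/r$, so that $\int(1+|\varpi|)^{-2m}\,du\lesssim r(r+|\Theta|)^{m-1}$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Estimation of $V$}

In this subsection all balls are Euclidean balls in $\R^d$.

\begin{lemma}\label{Vest}
\begin{itemize}
\item[(a)] If $f$ is supported in a ball of radius $r\in[\Lambda^{-1},2\Lambda^{-1/2}]$, then $\|Vf\|_1\lesssim T^{m/2}r^{1/2}\|f\|_2$.
\item[(b)] For all $f$ we have $\|Vf\|_1\lesssim T^{m/2}\Lambda^{(d-1)/2}\|f\|_1$.
\item[(c)] If $f$ is supported in a ball of radius $r_0\le\Lambda^{-1}$ and $\int f=0$, then the bound in (b) holds with the additional factor $r_0\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
By density and translation invariance in $u$, let $f\in C_0^\infty$ be supported in the ball with centre $(y,0)$ and radius $r\in[\Lambda^{-1},2\Lambda^{-1/2}]$. Fourier inversion in $x$, applied to $e^{\rho|x-y|^2/2}\widehat f(x,\mu)$, gives
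\[
\widehat f(\cdot,\mu)=\int f_\xi(\mu)\,\Gamma_{y,\xi}\,d\xi,
\]
where
\begin{equation}\label{fxi}
f_\xi(\mu):=\Big(\frac\rho{2\pi}\Big)^n\int e^{-i\rho\xi\cdot(x-y)+\rho|x-y|^2/2-i\mu\cdot u}f(x,u)\,dx\,du .
\end{equation}
By \eqref{V} and Lemma \ref{beam},
\[
Vf(x,\cdot)=(\Lambda/T)^{1/2}\int\!\!\int_{T/8}^{8T}\cF_\mu^{-1}\big(e^{i\rho\Theta}\,\tilde b\,f_\xi\big)\,d\tau\,d\xi .
\]
Let $N(\xi)$ be the sum, over $|\gamma|\le2m$, of the $L_2$-norms of $r^{-|\gamma|}\partial_\mu^\gamma f_\xi$ on $\Lambda/2\le|\mu|\le2\Lambda$. We estimate the $u$-integral by Lemma \ref{shell}. This gives the factor
\[
r^{1/2}\big(T\cE^2(1+|x-y_\tau|)\big)^{(m-1)/2}N(\xi)\,\omega(\tau)\,e^{-\Lambda|x-y_\tau|^2/8}.
\]
The $x$-integration then contributes $\Lambda^{-n/2}$, and the $\tau$-integration contributes $T\Lambda^{-1/2}\cE^{-L}$. After renaming $L$, we arrive at
\begin{equation}\label{master}
\|Vf\|_1\lesssim T^{m/2}\,r^{1/2}\,\Lambda^{-n/2}\int\jb{\xi}^{-L}N(\xi)\,d\xi .
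\end{equation}
Differentiate \eqref{fxi} and use $\Lambda^{-1}\le r\lesssim1$. We see that $r^{-|\gamma|}\partial_\mu^\gamma f_\xi$ is a finite sum of terms $O(\jb{\xi}^{2m})\,(Pf)_\xi(\mu)$, where $P$ is a monomial in $(z-(y,0))/r$. Note also that $\rho|x-y|^2\lesssim1$ on $\supp f$.

(a) Plancherel's theorem, first in $\xi$ for fixed $\mu$ and then in $\mu$, gives
\[
\int_{\rho\sim\Lambda}\int|(Pf)_\xi(\mu)|^2\,d\xi\,d\mu\lesssim\Lambda^n\|f\|_2^2.
\]
By the Cauchy--Schwarz inequality, the integral in \eqref{master} is $O(\Lambda^{n/2}\|f\|_2)$.

(b) By a partition of unity we may take $r=\Lambda^{-1}$. Since $|(Pf)_\xi|\lesssim\Lambda^n\|f\|_1$, we get $N(\xi)\lesssim\jb{\xi}^{2m}\Lambda^{n+m/2}\|f\|_1$. Insert this into \eqref{master}.

(c) Again take $r=\Lambda^{-1}$. On $\supp f$, the product of $P$ and the exponential in \eqref{fxi} has gradient $O(\Lambda\jb{\xi})$. As $\int f=0$, the bound for $N(\xi)$ improves by the factor $r_0\Lambda\jb{\xi}$.
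\end{proof}

\subsection{Summation in $k$}

Since $T^{m/2}\Lambda^{(d-1)/2}=\lambda^{(d-1)/2}T^{-(n-1)/2}$, part (b) proves the $L_1$-estimate of Proposition \ref{PB}.

Now let $f$ be an atom of the Euclidean Hardy space $H_1(\R^d)$. Thus $f$ is supported in a ball of radius $r$, has integral zero, and satisfies $\|f\|_2\le r^{-d/2}$. We claim that
\begin{equation}\label{atom}
\lambda^{-(d-1)/2}\|Vf\|_1\lesssim T^{-(n-1)/2}\big(\min\{r\Lambda,(r\Lambda)^{-1/2}\}+\Lambda^{-1/4}\big).
\end{equation}
For $r\le\Lambda^{-1}$ this follows from (c). For $\Lambda^{-1}\le r\le r_1:=2\Lambda^{-1/2}$ it follows from (a), since $d\ge2$. If $r>r_1$, cut $f$ into $O((r/r_1)^d)$ disjointly supported pieces, each living in a ball of radius $r_1$. Their $L_2$-norms add up to $O(r_1^{-d/2})$. So (a) gives $\|Vf\|_1\lesssim T^{m/2}\Lambda^{(d-1)/4}$, and \eqref{atom} follows again.

The last factor in \eqref{atom} is summable over dyadic $\Lambda\ge1/4$, uniformly in $r$. The errors $O(\lambda^{-L})$ add up to $O(T^{-L})$. Hence the analytic family $\sum_k2^{-k\varsigma}\widetilde W_{k,j}$ maps $H_1$ to $L_1$ with norm $O(T^{-(n-1)/2})$ when $\re\varsigma=(d-1)/2$. By the spectral theorem it is uniformly bounded on $L_2$ when $\re\varsigma=0$. The analytic interpolation theorem of Fefferman and Stein \cite{FS} gives the $L_p$-estimate of Proposition \ref{PB}.\qed

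\section{The lower bounds}

\subsection{Comparison with the Laplacian}

We use a transplantation argument, as in \cite{KST} and \cite{MSi}. Let $e$ be a unit vector in $\R^n$. The map $(x,u)\mapsto(Re+x,Ru)$ conjugates $G$ to
\[
G_R:=-\Delta_x-|e+x/R|^2\Delta_u.
\]
As $R\to\infty$, we have $G_Rf\to-\Delta f$ in $L_2$ for $f$ in the common core $C_0^\infty$. Hence $G_R\to-\Delta$ in the strong resolvent sense, and $F(G_R)\to F(-\Delta)$ strongly on $L_2$ for bounded continuous $F$. It follows that
\[
\|F(-\Delta)\|_{p\to p}\le\|F(G)\|_{p\to p}.
\]
On $\R^d$, $d\ge2$, the following facts are classical (see \cite{Mi,Pe} and \cite[Chapter IX]{St}). The operator $e^{i\sqrt{-\Delta}}(1-\Delta)^{-\alpha/2}$ is unbounded on $L_p$ for $\alpha<\alpha(d,p)$, and it is unbounded on $L_1$ for $\alpha=(d-1)/2$. The operator $\psi(\sqrt{-\Delta}/\lambda)e^{i\sqrt{-\Delta}}$ has norm $\sim\lambda^{(d-1)/2}$ on $L_1$.

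It remains to prove the lower bounds in Theorems \ref{T2} and \ref{T3} for $n=1$. The last case of Theorem \ref{T1} is Theorem \ref{T2} with $\beta=0$.

\subsection{Test functions for $n=1$}

Put $\epsilon:=1/(100m)$, and let $T_0$ be a large constant. We consider parameters with
\begin{equation}\label{adm}
T_0\le T\le\lambda^\epsilon,\qquad\lambda^{-0.41}\le r\le\lambda^{-0.4},\qquad M:=\lambda T .
\end{equation}
Fix nonzero smooth functions $\phi,\psi_0,\omega_0\ge0$ as follows. The function $\phi$ is supported in $(-1,1)$ and $\|\phi\|_2=1$. The function $\psi_0$ is supported in $(1,2)$. The function $\omega_0$ is $4\pi$-periodic and supported in $[\pi/6,\pi/3]+4\pi\Z$. Put
\[
e_\lambda(x):=e^{i\lambda x}\phi(x/r).
\]
For $M\le|\mu|\le2M$ with $\theta:=|\mu|/\lambda\in\supp\omega_0$, define $v^\pm_{\lambda,\mu}(x):=(\cos\theta)^{-1/2}e^{i\lambda\Phi^\pm}\phi(y^\pm/r)$, where
\[
y^\pm:=\frac{x\pm\theta^{-1}\sin\theta}{\cos\theta},\qquad\Phi^\pm:=\frac x{\cos\theta}\pm\frac{\tan\theta}2\Big(\frac1\theta+\theta x^2\Big).
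\]
The functions $e_\lambda$ and $v^\pm_{\lambda,\mu}$ have $L_2$-norm $r^{1/2}$. Since $r\ll1/T$, the supports of $v^+_{\lambda,\mu}$ and $v^-_{\lambda,\mu}$ are disjoint.

\begin{lemma}\label{wkb}
For $M\le|\mu|\le2M$ we have $\|(\sqrt{H_\mu}-\lambda)^Le_\lambda\|_2\lesssim r^{-L}r^{1/2}$. If in addition $\theta\in\supp\omega_0$, then
\[
\big\|e^{\pm i\sqrt{H_\mu}}e_\lambda-e^{\pm i\lambda/2}v^\pm_{\lambda,\mu}\big\|_2\lesssim\lambda^{-0.18}\,r^{1/2}.
\]
\end{lemma}

\begin{proof}
Conjugation by $e^{i\lambda x}$ turns $H_\mu-\lambda^2$ into $-2i\lambda\partial_x-\partial_x^2+|\mu|^2x^2$. By \eqref{adm}, both $r^{-2}$ and $M^2r^2$ are at most $\lambda/r$. So $\|(H_\mu-\lambda^2)^Le_\lambda\|_2\lesssim(\lambda/r)^Lr^{1/2}$. The first assertion follows from $|s-\lambda|\le|s^2-\lambda^2|/\lambda$ for $s\ge0$.

Next, $s=\frac\lambda2+\frac{s^2}{2\lambda}-\frac{(s-\lambda)^2}{2\lambda}$. Hence $e^{\pm i\sqrt{H_\mu}}e_\lambda$ differs from $e^{\pm i\lambda/2}S_\mu(\pm\theta)e_\lambda$ by $O((\lambda r^2)^{-1}r^{1/2})$ in $L_2$. Reduce the angle modulo $4\pi$ and use \eqref{mehler} with $\xi=\lambda+\xi_1$. The phase becomes
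\[
\lambda\Phi^\pm+\xi_1y^\pm\pm\frac{\tan\theta}{2|\mu|}\,\xi_1^2 .
\]
Omitting the last term gives exactly $v^\pm_{\lambda,\mu}$. By Plancherel's theorem, this costs $O((Mr^2)^{-1}r^{1/2})$ in $L_2$. Finally, $Mr^2\ge\lambda r^2\ge\lambda^{0.18}$.
\end{proof}

Let $a$ be a bounded function with $|a(\lambda)|\ge\lambda^{-C}$ and $|a'|\lesssim|a(\lambda)|/\lambda$ on $[\lambda/2,2\lambda]$. The first assertion of the lemma gives
\begin{equation}\label{freeze}
\|a(\sqrt{H_\mu})e_\lambda-a(\lambda)e_\lambda\|_2\lesssim|a(\lambda)|\,\lambda^{-1/2}r^{1/2}.
\end{equation}
For $w(s)=c_+e^{is}+c_-e^{-is}$, the second assertion then yields
\begin{equation}\label{pair}
\big\langle(aw)(\sqrt{H_\mu})e_\lambda,\,v^+_{\lambda,\mu}\big\rangle=a(\lambda)\,r\,\big(c_+e^{i\lambda/2}+O(\lambda^{-0.18})\big).
\end{equation}
Our dual test functions are
\[
g_{\lambda,T}(x,u):=M^{-m}\int e^{i\mu\cdot u}\,\psi_0(|\mu|/M)\,\omega_0(|\mu|/\lambda)\,v^+_{\lambda,\mu}(x)\,d\mu .
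\]
By Plancherel's theorem, $\|g_{\lambda,T}\|_2^2\lesssim rM^{-m}$, and
\begin{equation}\label{planch}
\langle F(\sqrt G)f,g_{\lambda,T}\rangle=M^{-m}\int\psi_0(|\mu|/M)\,\omega_0(|\mu|/\lambda)\,\big\langle F(\sqrt{H_\mu})\widehat f(\cdot,\mu),v^+_{\lambda,\mu}\big\rangle\,d\mu .
\end{equation}
Since $T\ge T_0$, the weight $M^{-m}\psi_0\,\omega_0$ in \eqref{planch} has integral $\sim1$.

\begin{lemma}\label{disp}
On $\Omega_T:=\{(x,u):1/(8T)\le|u|\le1/T\}$ we have $|g_{\lambda,T}|\lesssim\lambda^{-m/2}$. Outside $\Omega_T$ we have $|g_{\lambda,T}|\lesssim\lambda^{-L}$.
\end{lemma}

\begin{proof}
Fix $x$, and write $y=y^+$ and $\Phi=\Phi^+$. In polar coordinates,
\[
g_{\lambda,T}(x,u)=T^{-1}\int J(\lambda\theta u)\,A(\theta)\,e^{i\lambda\Phi(\theta)}\,d\theta,\qquad J(u):=\int_{S^{m-1}}e^{iu\cdot e}\,de,
\]
where $A(\theta):=(\theta/T)^{m-1}\psi_0(\theta/T)\,\omega_0(\theta)(\cos\theta)^{-1/2}\phi(y/r)$.

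On each component of $([\pi/6,\pi/3]+4\pi\Z)\cap[T,2T]$, the derivative of $\theta^{-1}\sin\theta$ is $\sim1/T$. So $A$ is supported in $O(T)$ intervals of length $O(rT)$, at most one in each period, on which $x=-\theta^{-1}\sin\theta+O(r)$. On these intervals, all $\theta$-derivatives of $y$ and $\Phi$ are $O(1/T)$, and $A^{(l)}=O((rT)^{-l})$. A direct calculation gives
\begin{align*}
\Phi'&=\frac1{2\theta}+\frac{\theta y^2}2+\frac{\tan\theta}2\,(x^2-\theta^{-2})=\frac1{2\theta}+O(T^{-2}),\\
\Phi''&=-\frac1{2\theta^2}+\frac{y^2}2+\theta yy'+\frac{x^2-\theta^{-2}}{2\cos^2\theta}+\frac{\tan\theta}{\theta^3}=-\frac1{\theta^2}+O(T^{-3}).
\end{align*}
Here we used $y=O(r)$, $r\le T^{-3}$ and $x^2-\theta^{-2}=-\theta^{-2}\cos^2\theta+O(r/T)$.

Consider a phase $\Phi+\nu\theta$, with $\nu\in\R$, whose derivative has modulus at least $T^{-2}$ on one of the intervals. Each integration by parts on this interval gains $T/(\lambda r)\le\lambda^{-1/2}$. So the interval contributes $O(\lambda^{-L})$. If $|u|<1/(8T)$, this applies to every interval, with $\nu=u\cdot e$.

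If $|u|\ge1/(8T)$, write
\[
J(\lambda\theta u)=\sum_\pm e^{\pm i\lambda\theta|u|}J_\pm(\lambda\theta|u|),
\]
where the $J_\pm$ are symbols of order $-(m-1)/2$, and take $\nu=\pm|u|$. For $|u|>1/T$, every interval is again negligible. On $\Omega_T$, all but $O(1)$ intervals are negligible, because the values of $1/(2\theta)$ in different periods are separated by $\gtrsim T^{-2}$. By van der Corput's lemma, each remaining interval contributes at most
\[
C\,T^{-1}\lambda^{-(m-1)/2}(\lambda T^{-2})^{-1/2}=C\lambda^{-m/2}.\qedhere
\]
\end{proof}

For dyadic $T$ the sets $\Omega_T$ have bounded overlap. In the two proofs below, $\Psi$ is a fixed Schwartz function on $\R^m$ with $\cF\Psi(\mu)=1$ for $|\mu|\le2$. Recall that now $d-1=m$.

\subsection{The lower bound in Theorem \ref{T3}}

Choose $s_0$ with $\psi(s_0)\ne0$. After replacing $\lambda$ by $\lambda/s_0$, the operator is $(aw)(\sqrt G)$ with $a(s)=\psi(s_0s/\lambda)$ and $w(s)=e^{is}$. Let $r=\lambda^{-0.4}$, and put
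\[
f:=e_\lambda(x)\,\lambda^{2m}\Psi(\lambda^2u),\qquad g:=\sum_Tg_{\lambda,T},
\]
where $T$ runs over the dyadic numbers in $[T_0,\lambda^\epsilon]$. Then $\|f\|_1\lesssim r$, and $\|g\|_\infty\lesssim\lambda^{-m/2}$ by Lemma \ref{disp}. By \eqref{pair} and \eqref{planch},
\[
|\langle(aw)(\sqrt G)f,g\rangle|\gtrsim r\log\lambda.
\]
So the norm on $L_1$ is $\gtrsim\lambda^{m/2}\log\lambda$.\qed

\subsection{The lower bound in Theorem \ref{T2}}

Let $1<p<2$ and $\alpha=m(1/p-1/2)$, and put $a(s):=(1+s^2)^{-\alpha/2}(\log(2+s^2))^{-\beta}$. Each of the three choices of $w$ has $c_+\ne0$.

Fix a large $M$. Put $r:=M^{-0.4}$ and $\nu:=rM^{-m}$. Let $T$ run over the dyadic numbers in $[T_0,M^{\epsilon/2}]$, and let $\lambda:=M/T$. There are $N\sim\log M$ such pairs $(\lambda,T)$, and all of them satisfy \eqref{adm}. Define
\[
f:=M^m\Psi(Mu)\sum_\lambda e_\lambda(x),\qquad g:=\sum_\lambda\epsilon_\lambda\,\lambda^\alpha g_{\lambda,M/\lambda},
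\]
with unimodular constants $\epsilon_\lambda$ to be chosen.

The $e_\lambda$ are almost orthogonal and supported in $|x|\le r$. Hence H\"older's inequality in $x$ gives
\begin{equation}\label{fnorm}
\|f\|_p\lesssim M^mN^{1/2}\nu^{1/p}.
\end{equation}
Next, $\|g_{\lambda,T}\|_2^2\lesssim\nu$ and $\alpha p'=m(p'-2)/2$. So Lemma \ref{disp} shows that
\[
\int_{\Omega_T}|\lambda^\alpha g_{\lambda,T}|^{p'}\,dz\lesssim\nu,\qquad\int_{\R^d\setminus\Omega_T}|\lambda^\alpha g_{\lambda,T}|^{p'}\,dz\lesssim M^{-L}\nu .
\]
By the bounded overlap of the $\Omega_T$,
\begin{equation}\label{gnorm}
\|g\|_{p'}\lesssim(N\nu)^{1/p'}.
\end{equation}

We now evaluate \eqref{planch}, where $\widehat f(\cdot,\mu)=\sum_{\lambda'}e_{\lambda'}$. The term $\lambda'=\lambda$ is given by \eqref{pair}. For $\lambda'\ne\lambda$, the first assertion of Lemma \ref{wkb} shows that $\langle F(\sqrt{H_\mu})e_{\lambda'},e_\lambda\rangle=O(M^{-L})$ for bounded $F$. By the second assertion and \eqref{freeze},
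\[
\big|\big\langle(aw)(\sqrt{H_\mu})e_{\lambda'},v^+_{\lambda,\mu}\big\rangle\big|\lesssim a(\lambda')\,r\,\lambda^{-0.18}.
\]
Since $a(\lambda')\lesssim M^{\epsilon\alpha}a(\lambda)\le M^{1/200}a(\lambda)$, these $N-1$ terms add up to $o(a(\lambda)r)$. Therefore
\[
|\langle(aw)(\sqrt G)f,\lambda^\alpha g_{\lambda,T}\rangle|\gtrsim\lambda^\alpha a(\lambda)\,r\sim N^{-\beta}M^m\nu .
\]
Choose the $\epsilon_\lambda$ so that these $N$ pairings have the same argument. With \eqref{fnorm} and \eqref{gnorm} we obtain
\[
\|(aw)(\sqrt G)\|_{p\to p}\gtrsim\frac{N^{1-\beta}M^m\nu}{M^mN^{1/2}\nu^{1/p}\,(N\nu)^{1/p'}}=N^{1/p-1/2-\beta}.
\]
As $M\to\infty$, this forces $\beta\ge1/p-1/2$. The proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3} are complete.\qed

\section*{Index of notation}

\begin{tabular}{ll}
$\alpha(d,p)$ & the critical index $(d-1)|1/p-1/2|$\\
$U,\ \rho,\ H_\mu$ & $(-\Delta_u)^{1/2}$, \ $|\mu|$, \ $-\Delta_x+\rho^2|x|^2$\\
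$S_\mu(\tau),\ \Gamma_{y,\xi}$ & Schr\"odinger group and Gaussians, Section 2.2\\
$W_k,\ W_k^{\el},\ W_{k,j}$ & dyadic pieces of the wave propagator, Section 3.2\\
$\lambda,\ M,\ T,\ \Lambda$ & size of $\sqrt G$, \ size of $U$, \ $M/\lambda$, \ $\lambda/T$
\end{tabular}

\end{document}
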